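\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\Hh}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\IC}{\operatorname{IC}}
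\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title[Jantzen filtrations with arbitrary parameters]{Jantzen filtrations for graded affine Hecke algebras with arbitrary parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Jantzen layers are semisimple for every graded affine Hecke
algebra. The reflection group may be non-crystallographic, the parameters and
the central character may be complex, and the inducing module may be any
irreducible module of a parabolic subalgebra. The filtration is the same for
all real dominant directions, and its multiplicities satisfy an explicit graded
character identity. For real data we also determine the sign of the Jantzen
form on each irreducible summand. We deduce the intersection cohomology formula
for all of Lusztig's geometric parameters, and semisimplicity of Jantzen layers
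for all reductive $p$-adic groups. The proof of the main theorem uses no
geometry: Hodge--Riemann relations are checked near infinity in the dominant
chamber and propagated inwards by the log-concavity of Gram determinants.
\end{abstract}
\maketitle

\section{Introduction}

Let $\fa$ be a Euclidean space and $R\subset\fa$ a finite reduced root system,
not necessarily crystallographic. Write $R^+$, $\Delta$ and $W$ for the positive
roots, the simple roots and the reflection group. We regard vectors of $\fa$ as
linear functions, so that $S=\operatorname{Sym}(\fa_\C)$ is the ring of
polynomial functions on $\fa_\C$. Let $k:R\to\C$ be any $W$-invariant function.
The graded affine Hecke algebra $\Hh=\C[W]\otimes S$ has group elements $T_w$
and cross relation
\[
 fT_s-T_s\,s(f)=k_\alpha\,\frac{f-s(f)}{\alpha}
 \qquad(f\in S,\ s=s_\alpha,\ \alpha\in\Delta).
\]

A subset $M\subset\Delta$ determines a root system $R_M$, a subalgebra
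$\Hh_M=\C[W_M]\otimes S$, the set $W^M$ of minimal representatives of $W/W_M$,
and the cone of \emph{dominant directions}
\[
 C_M=\{\eta\in\fa:\ (\alpha,\eta)=0\text{ for }\alpha\in M,\
 (\alpha,\eta)>0\text{ for }\alpha\in\Delta\setminus M\}.
\]
Put $C=C_\emptyset$. Let $\delta$ be an irreducible $\Hh_M$-module and let
$\eta\in C_M$. Denote by $\delta_t$ the module $\delta[[t]]$ on which
$\xi\in\fa$ acts as $\xi+t(\xi,\eta)$, and put
\[
 X=\Hh\otimes_{\Hh_M}\delta,\qquad X_{\C[[t]]}=\Hh\otimes_{\Hh_M}\delta_t .
\]
The element $\eta$ is central in $\Hh_M$. Its eigenvalue on $1\otimes\delta_t$
has $t$-coefficient $|\eta|^2$. Its eigenvalues on the quotient have
$t$-coefficients $(\eta,w\eta)<|\eta|^2$, where $1\ne w\in W^M$. After inverting
$t$ there is therefore a unique $\Hh_M$-linear projection $\pr$ onto
$1\otimes\delta_t[t^{-1}]$. The Jantzen filtration is
\begin{equation}\label{eq:J}
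 J^jX=\text{the image in $X$ of }
 \{x\in X_{\C[[t]]}:\ \pr(\Hh x)\subset t^j\delta_t\}\qquad(j\in\Z),
\end{equation}
with layers $\gr^j_JX=J^jX/J^{j+1}X$. The map $x\mapsto(h\mapsto\pr(hx))$ is, up
to a scalar, the only intertwiner from the induced to the coinduced module over
$\C((t))$. So \eqref{eq:J} is the usual filtration, with a definite numbering.
For a standard module it puts the Langlands quotient in layer zero
(Corollary~\ref{cor:standard}).

Let $L$ be an irreducible module for $\Hh$ or $\Hh_M$, and let $y\in C$. If $y$
has Jordan blocks of sizes $b_1,b_2,\dots$ on the generalized weight space
$L_\lambda$, put
\[
 \ch_\lambda L=\sum_i(v^{b_i-1}+v^{b_i-3}+\dots+v^{1-b_i}),\qquad
 \ch L=\sum_\lambda(\ch_\lambda L)\,\mathbf e^\lambda .
\]
We shall see that this does not depend on $y$. With
$R(w)=\{\beta\in R^+:w\beta\notin R^+\}$, put
\[
 \ell(w,\lambda)=\#\{\beta\in R(w):\beta(\lambda)=\pm k_\beta\ne0\}
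 -2\,\#\{\beta\in R(w):\beta(\lambda)=0\ne k_\beta\}.
\]
When $k$ is real, let $\bullet$ be the conjugate-linear anti-involution that
fixes $\fa$ and sends $T_w$ to $T_{w^{-1}}$. A nondegenerate
$\bullet$-invariant Hermitian form on $\delta$ extends uniquely to an invariant
form on $X_{\C[[t]]}[t^{-1}]$, with $\bar t=t$. Multiplied by $t^{-j}$, it
induces the \emph{Jantzen form} on $\gr_J^jX$.

\begin{maintheorem}
Let $R$, $k$, $M$ and the irreducible module $\delta$ be arbitrary, and let
$\eta\in C_M$.
\begin{enumerate}
\item Every layer $\gr^j_JX$ is semisimple, and $J^\bullet X$ does not depend on
$\eta$.
\item The multiplicities in the layers satisfy
\begin{equation}\label{eq:ch}
 \sum_{j,L}[\gr^j_JX:L]\,v^j\ch L
 =\sum_{w\in W^M}\sum_\lambda v^{\ell(w,\lambda)}(\ch_\lambda\delta)\,
 \mathbf e^{w\lambda}.
\end{equation}
\item Suppose that $k$ is real. One can attach to each irreducible $L$ with real
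central character an integer $a(L)$ and a nondegenerate $\bullet$-invariant form
$(\,,\,)_L$ with the following property. For each $\delta$ with real central
character and a nondegenerate $\bullet$-invariant form, there is an integer $b$
such that, for every $j$, the layer $\gr^j_JX$ with its Jantzen form is an
orthogonal sum of modules
\[
 \bigl(L,\ (-1)^{(j+b-a(L))/2}(\,,\,)_L\bigr),\qquad j+b-a(L)\text{ even}.
\]
\end{enumerate}
\end{maintheorem}

Section~\ref{sec:cons} combines this theorem with results from the literature.
For real nonzero parameters, \eqref{eq:ch} determines the multiplicities and
gives them a Kazhdan--Lusztig characterization. For every algebra attached to a
cuspidal local system, they are given by local intersection cohomology.
Semisimplicity extends to twisted graded Hecke algebras, and from there to
parabolic induction of any irreducible representation in any reductive $p$-adic
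group.

\subsection*{The convexity argument}
The completion of $\Hh$ at a central character is the completion of an explicit
graded algebra. The deformed module is graded, so its fibre at a small $t>0$
carries a filtration $F_p$ by degree. We consider the determinants $\tau_p(y)$
of the form $\langle e^{-y}g^{-1}\cdot,\cdot\rangle$ on $F_p$. Here $y$ is
dominant and $g$ is a fixed correction factor. Wherever these forms have the
Hodge--Riemann signs, $\log|\tau_p|$ is concave. After a piecewise linear
correction, concavity survives reflection in the walls. For a principal series
the signs can be computed near infinity, and concavity then rules out any zero
of $\tau_p$.

The same concavity bounds the generators of the algebra in the Hodge norm as
$t\to0$. The limit module is the sum of the Jantzen layers, and a second
convexity argument shows that it is semisimple. General inducing modules are
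reached as limits of principal series.

\subsection*{Relation with earlier work}
Beilinson and Bernstein \cite{BB} proved Jantzen's conjecture in category
$\cO$. The question for Hecke algebras goes back to Rogawski \cite{Rog}. In type
$A$ a solution was announced by Ginzburg \cite{Gin}, and Suzuki \cite{Suz} gave
a proof. Following an unpublished note of Grojnowski, Fujita and Hernandez
\cite{FH} used hard Lefschetz to treat simply-laced quantum loop algebras and
certain quiver Hecke algebras.

The closest results are those of Ciubotaru \cite{Ciu} and Droschl \cite{Dro}.
Ciubotaru proves semisimplicity and the intersection cohomology formula for
standard modules. He assumes a crystallographic root system, equal parameters,
a real central character and a rational dominant direction. For geometric
unequal parameters he gives a conditional reduction
\cite[Section~5.1]{Ciu}. Droschl treats $p$-adic $\mathrm{GL}_n$, including
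products of two arbitrary irreducible representations. Both proofs use perverse
sheaves. Dominance cannot be dropped, by the examples in
\cite[Section~8.4]{Wil} and \cite[Appendix~A]{Ciu}.

Barbasch and Ciubotaru conjectured the multiplicity formula and the sign rule
for algebras of geometric type \cite[Conjectures~6.2.2 and~6.3.2]{BC}. They
proved the sign rule at regular central character. Its model for real groups is
in \cite{ALTV}.

Several of our tools are borrowed. The graded model is of the kind introduced by
Brundan--Kleshchev \cite{BK} and Rouquier \cite{Rou}; see \cite{Sau} for other
root systems. Expressing Jantzen statements through Gram determinants on a
degree filtration follows Williamson \cite{Wil}. Lemma~\ref{lem:curv} is
Griffiths' curvature computation for a nilpotent orbit, and
Proposition~\ref{prop:ss} imitates the theorem of the fixed part
\cite{Gri,Sch}. The passage from infinity to the interior is in the spirit of
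Bochner's tube theorem. We prove what we need of all of these.

\subsection*{Conventions and organization}
Rescaling roots and parameters together, we assume that all roots are unit
vectors. We use the Bruhat order through its lifting property and the following
standard fact: if $\zeta\in C_M$ and $w'<w$ in $W^M$, then $w'\zeta-w\zeta$ is a
nonzero nonnegative combination of simple roots.

Section~\ref{sec:model} constructs the graded model, and
Section~\ref{sec:convex} proves the convexity statements.
Section~\ref{sec:ps} treats principal series. Section~\ref{sec:deg} passes to
the limit and proves the main theorem. Section~\ref{sec:cons} contains the
consequences, and Appendix~\ref{app} illustrates the signs in rank one.

\section{The graded model}\label{sec:model}

\subsection{Completion at a central character}
Fix a $W$-orbit $I\subset\fa_\C$. The completion $\widehat\Hh$ of $\Hh$ at the
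corresponding maximal ideal of $S^W$ contains
$\widehat S_I=\bigoplus_{\lambda\in I}\C[[\fa]]e_\lambda$, in which $f\in S$
becomes $\sum f(\lambda+\cdot\,)e_\lambda$. From now on $\xi\in\fa$ stands for
the local coordinate $\sum\xi e_\lambda$. On a finite-dimensional
$\widehat\Hh$-module it acts as the nilpotent part of the original generator.

Put $S_I=\bigoplus Se_\lambda$, and let $\widehat Q_I$ be the total ring of
fractions of $\widehat S_I$. The group $W$ acts by
$w(fe_\lambda)=w(f)e_{w\lambda}$. Let $\tilde c_\beta\in\widehat Q_I$ be the
expansion of the rational function $1-k_\beta/\beta$. As in \cite{Lu89},
$\widehat\Hh=\bigoplus T_w\widehat S_I$ embeds in $\widehat Q_I\rtimes W$ by
\[
 T_s\longmapsto\tilde c_\alpha s+1-\tilde c_\alpha .
\]

Let $m_\lambda(\beta)$ be the order of $1-k_\beta/\beta$ at $\lambda$. The pair
$(m_\lambda(\beta),m_\lambda(-\beta))$ is $(0,0)$, $(1,0)$, $(0,1)$ or
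$(-1,-1)$. In the last case we call $\beta$ \emph{singular} at $\lambda$; then
$s_\beta\lambda=\lambda$. Let $\varepsilon_\beta$ be the sum of the $e_\lambda$
at which $\beta$ is singular, and define
\[
 c_\beta=\sum_\lambda\beta^{m_\lambda(\beta)}e_\lambda,\qquad
 \psi_s=c_\alpha s-\alpha^{-1}\varepsilon_\alpha
 \quad(s=s_\alpha,\ \alpha\in\Delta).
\]
Then $\tilde c_\beta/c_\beta\in\widehat S_I^\times$, and $\psi_s$ commutes with
the $s$-invariant elements of $\widehat S_I$.

Let $A$ be the algebra generated by $S_I$ and the $\psi_s$. Grade it by giving
$\fa$ degree one, and the $e_\lambda$ and $W$ degree zero. Let $\psi_w$ be the
product of the $\psi_s$ along a chosen reduced word for $w$. Then
$\psi_we_\lambda\in e_{w\lambda}A$ has degree
\[
 q(w,\lambda)=\sum_{\beta\in R(w)}m_\lambda(-\beta).
\]

\begin{lemma}\label{lem:pbw}
One has $\widehat\Hh=\bigoplus_w\psi_w\widehat S_I$ and
$A=\bigoplus_w\psi_wS_I$.
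\end{lemma}

\begin{proof}
The difference $T_s-(\tilde c_\alpha/c_\alpha)\psi_s$ lies in $\widehat S_I$,
because the poles cancel where $\alpha$ is singular. So the $\psi_w$ and the
$T_w$ are related by a triangular matrix with units on the diagonal. This gives
the first formula. The $\psi_we_\lambda$ are homogeneous, and triangular with
respect to the $we_\lambda$. The coefficients of a homogeneous element of $A$
are therefore homogeneous rational functions. They lie in $\widehat S_I$, so
they are polynomials.
\end{proof}

Call a finite-dimensional $A$-module \emph{nilpotent} if $\fa$ acts nilpotently.
By the lemma, these are the finite-dimensional $\Hh$-modules with weights in
$I$. The simple ones are modules over a finite-dimensional graded quotient of
$A$, so each has a grading, unique up to shift.

Let $A_M$ be generated by $S_I$ and the $\psi_{s_\alpha}$ with $\alpha\in M$. It
is the product of the algebras attached to $R_M$ and the $W_M$-orbits in $I$,
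and $A=\bigoplus_{w\in W^M}\psi_wA_M$.

Put $c=\prod_{\beta>0}c_\beta$. Let $\dagger$ be the conjugate-linear
anti-involution that fixes $\fa$ and the $e_\lambda$ and satisfies
$w^\dagger=cw^{-1}c^{-1}$. Since $c/c_\alpha$ is $s$-invariant,
$\psi_s^\dagger=\psi_s$. So $\dagger$ preserves $A$ and $A_M$. Unless $\bullet$
is mentioned, an \emph{invariant form} is a $\dagger$-invariant Hermitian form.

Put $n(\lambda)=\sum_{\beta>0}m_\lambda(\beta)$. Then
\begin{equation}\label{eq:n}
 2q(w,\lambda)-n(w\lambda)+n(\lambda)=\ell(w,\lambda),\qquad
 (e_\lambda A^pe_\mu)^\dagger=e_\mu A^{p+n(\mu)-n(\lambda)}e_\lambda .
\end{equation}
A form on a graded module $N$ has \emph{weight $a$} if it pairs $e_\lambda N^p$
only with $e_\lambda N^{a+n(\lambda)-p}$.

\subsection{Forms on induced modules}
Let $U$ be a finite-dimensional $A_M$-module with a nondegenerate invariant
form. Suppose that the joint eigenvalues of $\fa$ on $U$ are real and close to a
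point $\zeta\in C_M$. As in the Introduction, $1\otimes U$ is a spectral
subspace for $\zeta$ in $Y=A\otimes_{A_M}U$, with an $A_M$-linear projection
$\pr$. Every invariant form makes it orthogonal to $\ker\pr$. Hence
\begin{equation}\label{eq:form}
 \langle h\otimes u,x\rangle=\langle u,\pr(h^\dagger x)\rangle
\end{equation}
is the unique invariant sesquilinear extension of the form on $U$. By uniqueness
it is Hermitian. It varies continuously with $U$.

An increasing filtration of $U$ with $A_M^qF_p\subset F_{p+q}$ induces the
filtration
\[
 F_pY=\sum_qA^q\otimes F_{p-q}U
 =\bigoplus_{w\in W^M,\,\lambda}\psi_w\otimes e_\lambda F_{p-q(w,\lambda)}U .
\]

\begin{lemma}\label{lem:bw}
Suppose that $\zeta$ is the only eigenvalue of $\fa$ on $U$. Then $Y$ is the
orthogonal sum of the generalized eigenspaces $Y_w$ with eigenvalues $w\zeta$,
$w\in W^M$. There are isomorphisms $b_w:U\to Y_w$ such that
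$fb_w=b_ww^{-1}(f)$ for $f\in S_I$, and
\[
 \psi_w\otimes u-b_wu\in\sum_{w'<w}Y_{w'},\qquad
 \langle b_wu,b_wu'\rangle
 =\Bigl\langle\prod_{\beta\in R(w)}c_\beta c_{-\beta}\,u,\,u'\Bigr\rangle .
\]
\end{lemma}

\begin{proof}
If $w<sw$ in $W^M$, then $(\alpha,w\zeta)>0$. So
$\phi_s=\psi_s+\alpha^{-1}\varepsilon_\alpha=c_\alpha s$ is defined on
$Y_w\oplus Y_{sw}$. It is self-adjoint and satisfies $f\phi_s=\phi_ss(f)$. Its
square $c_\alpha c_{-\alpha}$ is invertible. Let $b_w$ be the product of the
$\phi_s$ along the chosen word for $w$. Only triangularity remains to be
checked. It follows by induction from the lifting property, since $\psi_s$ maps
$Y_{w'}$ into the sum of the eigenspaces for $w'\zeta$ and $sw'\zeta$.
\end{proof}

\section{Gram determinants and convexity}\label{sec:convex}

\subsection{Polarized modules}
A \emph{Hermitian filtered module} is a finite-dimensional $A$-module $N$ with a
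nondegenerate invariant form and a finite increasing filtration $(F_p)_{p\in\Z}$
such that $A^qF_p\subset F_{p+q}$. We also require the eigenvalues of the roots
to lie in $(-1,1)$. Put
\[
 g=\prod_{\beta>0}(1+\varepsilon_\beta\beta),\qquad
 B_y(x,x')=\langle e^{-y}g^{-1}x,x'\rangle\qquad(y\in\overline C).
\]
Let $\tau_p(y)$ be the determinant of $B_y$ on $F_p$ in a fixed basis.

We say that $y$ \emph{polarizes} $N$ if every $\tau_p(y)$ is nonzero and
$(-1)^pB_y$ is positive definite on $N^{(p)}=F_p\cap F_{p-1}^\perp$, the
orthogonal being taken for $B_y$. This condition is open, and it is closed in
the locus where no $\tau_p$ vanishes. The same is true in continuous families.
The module is \emph{polarized} if every $y\in\overline C$ polarizes it. An
orthogonal filtered direct summand of a polarized module is polarized.

Let $y$ polarize $N$. Write $\pi_p$ for the projection onto $N^{(p)}$, and
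$\pi_{\le p}$ for the $B_y$-orthogonal projection onto $F_p$. With
$\Theta=\sum(-1)^p\pi_p$, the \emph{Hodge metric} $h=B_y(\Theta\,\cdot,\cdot)$
is positive definite. Adjoints $Z^*$ and Hilbert--Schmidt norms refer to $h$. We
write $Z_i=\sum_p\pi_{p+i}Z\pi_p$. The $B_y$-adjoint of $Z_i$ is
$(-1)^iZ_i^*$. Each $\xi\in\fa$ is $B_y$-self-adjoint and maps $F_p$ to
$F_{p+1}$. Therefore
\[
 \xi=\xi_{-1}+\xi_0+\xi_1,\qquad\xi_0^*=\xi_0,\qquad\xi_{-1}=-\xi_1^* .
\]
For a submodule $N'$, let $\pi$ be the $h$-orthogonal projection onto $N'$, and
let $\Psi(y)=\log\det(h|_{N'})$ in a fixed basis. On the boundary of $C$,
derivatives are those of the analytic continuation from $C$.

\begin{lemma}[Curvature]\label{lem:curv}
At a polarizing point, for $\xi\in\fa$,
\begin{gather}
 \partial_\xi\log|\tau_p|=-\tr(\pi_{\le p}\xi),\qquad
 \partial_\xi^2\log|\tau_p|=-\|\xi_1\pi_p\|^2,\label{eq:tau}\\
 \|\xi\|^2=\tr(\xi^2)-4\sum_p\partial_\xi^2\log|\tau_p|,\label{eq:norm}\\
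 \partial_\xi\Psi=-\tr(\xi|_{N'})+2\tr(\pi\xi_1),\qquad
 \partial_\xi^2\Psi=2\|[\pi,\xi_1]\|^2 .\label{eq:psi}
\end{gather}
If $\partial_\xi^2\Psi=0$, then $\pi$ commutes with $\xi$.
\end{lemma}

\begin{proof}
Suppose that a form $B$ varies by $\dot B=B(Z\cdot,\cdot)$, and let $P$ be the
orthogonal projection onto a fixed nondegenerate subspace. Then
$\dot P=PZ(1-P)$, and the logarithmic derivative of the determinant on that
subspace is $\tr(PZ)$. For $B_y$ we have $Z=-\xi$. This gives \eqref{eq:tau}.
Formula \eqref{eq:norm} follows from
$\tr(\xi^2)=\|\xi_0\|^2-2\|\xi_1\|^2$.

We also obtain $\dot\pi_{\le p}=[\pi_{\le p},Z_{-1}]$, and hence
$\dot\pi_p=[\pi_p,Z_{-1}]$. Differentiating the definitions of $\Theta$, $Z_1$
and $h$ gives
\[
 \dot\Theta=2\Theta Z_{-1},\qquad \dot Z_1=-[Z_1,Z_1^*],\qquad
 \dot h=h\bigl((Z-2Z_1)\,\cdot,\cdot\bigr).
\]
Thus $\dot\Psi=\tr(Z|_{N'})-2\tr(\pi Z_1)$. Put $E=\pi Z_1(1-\pi)$ and
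$E'=(1-\pi)Z_1\pi$. The operator $Z-2Z_1$ is $h$-self-adjoint, and
$(1-\pi)Z\pi=0$. Hence $\dot\pi=\pi(Z-2Z_1)(1-\pi)=-2E'^*$, and
\[
 \ddot\Psi=-2\tr(\dot\pi Z_1)+2\tr(\pi[Z_1,Z_1^*])
 =4\|E'\|^2+2\bigl(\|E\|^2-\|E'\|^2\bigr).
\]
This is \eqref{eq:psi}. If $E=E'=0$, then $\pi$ commutes with $Z_1$ and with
$Z-2Z_1$.
\end{proof}

\subsection{Reflection in the walls}
Let $y$ be a polarizing point with $(\alpha,y)=0$, where $\alpha\in\Delta$, and
put $s=s_\alpha$. Write $N=N^\circ\oplus N^+\oplus N^-$, where $N^\pm$ is the
sum of the $e_\lambda N$ with $m_\lambda(\pm\alpha)=1$ and $N^\circ$ is the sum
of the others. Both $e^{-y}$ and $g/(1+\varepsilon_\alpha\alpha)$ commute with
$\psi_s$.

On $N^\circ$ define $\varsigma=\psi_s+\varepsilon_\alpha(1+\alpha\psi_s)$. Where
$\alpha$ is not singular, $\varsigma=s$. Where it is singular,
$\varsigma=1+(1+\alpha)\psi_s$; there $\psi_s$ has degree $-1$, and
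$\psi_s^2=0$, $\psi_s\alpha+\alpha\psi_s=-2$. In both cases
\begin{equation}\label{eq:sigma}
 \varsigma^2=1,\qquad\varsigma F_p\subset F_p,\qquad
 \varsigma\alpha+\alpha\varsigma=-2\varepsilon_\alpha,\qquad
 (g^{-1}\varsigma)^\dagger=g^{-1}\varsigma .
\end{equation}
So $\varsigma$ is an isometry of $B_y$. It commutes with the $\pi_p$ and is
unitary for $h$.

On the other two summands, $\psi_s$ gives maps $\su:N^+\to N^-$ and
$\sv:N^-\to N^+$, which we extend by zero. They are adjoint for $B_y$, and they
raise the filtration by at most $0$ and $1$ respectively. Hence
\begin{equation}\label{eq:uv}
 \su=\su_0+\su_{-1},\qquad\sv=\su_0^*-\su_{-1}^*,\qquad
 \alpha=[\sv,\su]\ \text{ on }N^+\oplus N^- .
\end{equation}

\begin{lemma}[Normal derivatives]\label{lem:wall}
At such a point $y$,
\begin{gather}
 \partial_\alpha\log|\tau_p|
 =\tr(\varepsilon_\alpha\varsigma|_{F_p})-\|\pi_p\su_{-1}\|^2\le\dim N,
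 \label{eq:wall1}\\
 \|\su\|^2=\|\sv\|^2=\tr(\alpha|_{N^+})+2\|\su_{-1}\|^2,\label{eq:wall2}\\
 4\tr(\pi\alpha_1)=\|[\pi,\su]\|^2+\|[\pi,\sv]\|^2 .\label{eq:wall3}
\end{gather}
\end{lemma}

\begin{proof}
On $N^\circ$, \eqref{eq:sigma} gives
$\tr(\pi_{\le p}\alpha)=-\tr(\pi_{\le p}\varepsilon_\alpha\varsigma)$. On
$N^+\oplus N^-$,
\[
 \tr(\pi_{\le p}\alpha)=\tr([\pi_{\le p},\sv]\su)
 =-\tr(\sv_1\pi_p\su_{-1})=\|\pi_p\su_{-1}\|^2 .
\]
This proves \eqref{eq:wall1}. Formula \eqref{eq:wall2} follows from
$\tr(\sv\su)=\|\su_0\|^2-\|\su_{-1}\|^2$.

On $N^\circ$ the involution $\varsigma$ commutes with $\pi$ and anticommutes
with $\alpha_1$. So this summand contributes nothing to $\tr(\pi\alpha_1)$. On
$N^+\oplus N^-$,
\[
 4\alpha_1=4[\sv_1,\su_0]=[\sv-\su^*,\su+\sv^*]
 =[\sv,\su]+[\su,\sv]^*+[\su,\su^*]+[\sv,\sv^*].
\]
Since $\su$ and $\sv$ preserve $N'$, the first two terms have trace zero against
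$\pi$. The last two give \eqref{eq:wall3}.
\end{proof}

Extend $\tau_p$, $\Psi$ and the notion of a polarizing point from $\overline C$
to $\fa$ by $W$-invariance. Put
\[
 f_p(y)=\log|\tau_p(y)|-(\dim N)\sum_{\beta>0}|(\beta,y)| .
\]

\begin{proposition}\label{prop:concave}
The function $f_p$ is concave on every segment of polarizing points that does
not meet the intersection of two distinct root hyperplanes. If $N$ is polarized,
then $f_p$ is concave on $\fa$.
\end{proposition}

\begin{proof}
In a closed chamber this is \eqref{eq:tau}. On $\overline C$, the sum in the
definition of $f_p$ has derivative $1$ in the direction of each simple root
$\alpha$. So $\partial_\alpha f_p\le0$ on the wall of $\alpha$, by
\eqref{eq:wall1}. When a segment crosses that wall, invariance under $s_\alpha$
shows that the derivative of $f_p$ jumps by a positive multiple of
$\partial_\alpha f_p$. This proves the first assertion. The segments considered
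are dense among all segments, which gives the second.
\end{proof}

We shall repeatedly use the following \emph{limit principle}. A pointwise limit
$\phi$ of positive log-concave functions on an open convex set satisfies
$\phi(y)^2\ge\phi(y+\xi)\phi(y-\xi)$. If $\phi$ is nonzero on a dense open
subset, it therefore has no zeros. Applied to $e^{f_p}$, with $\tau_p$ analytic
on $\overline C$, this gives the next statement.

\begin{corollary}\label{cor:limit}
Let $N_r$, $0\le r<r_0$, be a continuous family of Hermitian filtered modules on
a fixed filtered vector space, polarized for $r>0$. If no $\tau_p$ vanishes
identically for $N_0$, then $N_0$ is polarized.\qed
\end{corollary}

\section{Principal series}\label{sec:ps}

Let $\mu\in I$ and $\zeta\in C$. Let $\C_{\mu,\zeta}$ be the one-dimensional
$S_I$-module on which $e_\mu$ acts by $1$ and $\xi$ acts by $(\xi,\zeta)$. Give
its generator norm $1$ and filtration level $0$. The induced module
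$P(\mu,\zeta)=A\otimes_{S_I}\C_{\mu,\zeta}$ then has a form and a filtration.

\begin{theorem}\label{thm:ps}
If $(\beta,\zeta)<1$ for all roots $\beta$, then $P(\mu,\zeta)$ is polarized.
\end{theorem}

\begin{proof}
Vectors orthogonal to $R$ act by real scalars, so we may assume that $R$ spans
$\fa$. Rank zero is trivial. By Lemma~\ref{lem:bw}, the vectors $b_w=b_w(1)$ are
orthogonal for every $B_y$. Put $\hat b_w=e^{(y,w\zeta)/2}b_w$. Every
$\beta\in R(w)$ is positive on $\zeta$, so
\[
 B_y(\hat b_w,\hat b_w)=(-1)^{q(w,\mu)}\kappa_w,
\]
where $\kappa_w>0$ does not depend on $y$.

\step{Step 1: points near infinity.}
Let $y_n\in\overline C$ tend to infinity, with $y_n/|y_n|\to\xi$. Suppose that
$\xi$ is positive on all simple roots except possibly one, $\alpha$. We claim
that $y_n$ is polarizing for large $n$.

Put $s=s_\alpha$, and group the elements of $W$ in pairs $w<sw$. The vectors
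$\psi_w\otimes1$ and $\psi_s\psi_w\otimes1$ form a basis adapted to $F$, with
levels $q(w,\mu)$ and $q(sw,\mu)$. Multiply them by $e^{(y_n,w\zeta)/2}$ and
$e^{(y_n,sw\zeta)/2}$ respectively.

Let $w''\in\{w,sw\}$, and let $w'<w''$ with $w'\notin\{w,sw\}$. Since
$|w'\zeta|=|w''\zeta|$, the vector $w'\zeta-w''\zeta$ is not a multiple of
$\alpha$. It is a nonnegative combination of simple roots, so
$(y_n,w'\zeta-w''\zeta)\to+\infty$. By Lemma~\ref{lem:bw}, the two rescaled
vectors are therefore
\begin{equation}\label{eq:block}
 \hat b_w,\qquad \hat b_{sw}-\epsilon\,a^{-1}\vartheta_n\hat b_w,
\end{equation}
up to terms whose coefficients in the basis $(\hat b_{w'})$ tend to zero. Here
$a=(\alpha,w\zeta)\in(0,1)$ and $\vartheta_n=e^{-a(\alpha,y_n)}\in(0,1]$. The
number $\epsilon$ is $1$ if $\alpha$ is singular at $w\mu$, and $0$ otherwise.

Each plane \eqref{eq:block} has the required signs, for any value of
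$\vartheta_n$ in $[0,1]$. This is clear if $\epsilon=0$. If $\epsilon=1$, then
$q(sw,\mu)=q(w,\mu)-1$ and
\[
 \kappa_{sw}=a^{-2}\,\frac{1+a}{1-a}\,\kappa_w>a^{-2}\kappa_w .
\]
So the second vector, which has the lower level, has the sign of $\hat b_{sw}$.
The plane has signature $(1,1)$, so the orthogonal line has the sign of
$\hat b_w$. Different planes are orthogonal. The claim follows, since $[0,1]$ is
compact and the sign conditions are open.

In rank one, \eqref{eq:block} is exact for every $y$, and the theorem is proved.
Assume from now on that the rank is at least two.

\step{Step 2: propagation to the interior.}
Let $\Pi\subset\fa$ be a plane through $0$ in which no nonzero vector lies on
two root hyperplanes. By Step~1, the non-polarizing points of $\Pi$ form a
compact set. Suppose that it contains a nonzero point, and choose such a point
$y_0$ of maximal norm.

Take $0\ne\xi\in\Pi$ orthogonal to $y_0$. The points $y_0\pm\xi$ are polarizing.
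So are all points of the segment $\varrho\,[y_0-\xi,y_0+\xi]$ when $\varrho>1$.
Apply Proposition~\ref{prop:concave} to this segment and let $\varrho\to1$. We
obtain $\tau_p(y_0)\ne0$ for every $p$. Since $y_0$ is a limit of polarizing
points, it is polarizing, a contradiction.

Every point on at most one root hyperplane lies in such a plane $\Pi$, so it is
polarizing. Any other point is the midpoint of a segment with regular ends.
Generic small translates of that segment satisfy the hypothesis of
Proposition~\ref{prop:concave}, and the same limit argument applies.
\end{proof}

\section{Degeneration and semisimplicity}\label{sec:deg}

\subsection{Nilpotent polarized modules}

\begin{proposition}\label{prop:ss}
A nilpotent polarized module is semisimple.
\end{proposition}

\begin{proof}
Let $N'$ be a submodule. By \eqref{eq:psi}, the function $\Psi$ is convex on
each chamber. By \eqref{eq:psi} and \eqref{eq:wall3}, $\partial_\alpha\Psi\ge0$
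on the wall of each simple root $\alpha$. As in
Proposition~\ref{prop:concave}, $\Psi$ is convex on $\fa$. Since $N$ is
nilpotent, $e^\Psi$ is a rational function on each ray from $0$. So $\Psi$ grows
at most logarithmically at both ends of each line through $0$, and it is
constant.

Now take $y=0$, which lies on every wall. The vanishing of the derivatives of
$\Psi$ shows that $\pi$ commutes with $\fa$, and with $\su$ and $\sv$ for each
simple root. It also commutes with the self-adjoint operators $e_\lambda$ and
the unitary operators $\varsigma$, since they preserve $N'$. Where $\alpha$ is
singular, $\psi_s=(1+\alpha)^{-1}(\varsigma-1)$. Hence $\pi$ commutes with $A$.
\end{proof}

\begin{proposition}\label{prop:split}
Let $N$ be a nilpotent polarized module with a $\frac12\Z$-grading compatible
with that of $A$. Suppose that the $F_p$ are graded subspaces and that the form
has a weight. Then $N$ is an orthogonal filtered direct sum of graded simple
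submodules $L$. For each of them there is an integer $j$ such that
$F_pL=\bigoplus_{d\le p-j/2}L^d$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:ss}, $A$ acts through a product of graded matrix
algebras $\End(L)$. Using homogeneous matrix units, write $N=\bigoplus L\otimes
V_L$. Here $V_L$ is a graded space with a filtration by graded subspaces, and
$F_pN=\bigoplus_L\sum_qL^q\otimes F_{p-q}V_L$.

Choose $L$ whose isotypic component meets the lowest nonzero step of $F$. Choose
a homogeneous $m\ne0$ in the lowest nonzero step of $V_L$. The form $B_0$ is
definite on the lowest step of $F$. So the invariant form is nonzero, and hence
nondegenerate, on the simple graded submodule $L\otimes m$.

The orthogonal projection onto $L\otimes m$ is homogeneous and $A$-linear. It
therefore comes from a projection $V_L\to\C m$, and it preserves $F$ by the
choice of $m$. Split off $L\otimes m$ and use induction.
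\end{proof}

\begin{lemma}\label{lem:far}
Let $N$ be nilpotent and polarized, let $\xi\in C$, and let
$\phi\in\widehat S_I^\times$. For large real $z$, the form
$\langle e^{-z\xi}\phi\,\cdot,\cdot\rangle$ is nondegenerate on every
$e_\lambda F_p$.
\end{lemma}

\begin{proof}
On $C$ the function $\tau_p$ is a polynomial, say of degree $d$. Its top
homogeneous part is the limit of $z^{-d}\tau_p(z\,\cdot)$. By \eqref{eq:tau} and
the limit principle, that part does not vanish at $\xi$. So the second
derivatives of $\log|\tau_p|$ at $z\xi$ are $O(z^{-2})$. By \eqref{eq:norm},
each element of $\fa$ has Hodge norm $O(z^{-1})$ at that point. Thus $g\phi$
acts on $e_\lambda N$ as a fixed nonzero scalar plus an operator of norm
$O(z^{-1})$. Now compute $B_{z\xi}(g\phi\,\cdot,\cdot)$ in an $h$-orthonormal
basis adapted to the spaces $e_\lambda N^{(p)}$.
\end{proof}

Call a finite-dimensional graded module \emph{pure of weight $a$} if it has a
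form of weight $a$ and is polarized for the filtration
$F_p=\bigoplus_{q\le p}N^q$. By Proposition~\ref{prop:split}, it is an
orthogonal sum of simple pure modules of weight $a$.

\begin{corollary}[Hard Lefschetz]\label{cor:HL}
If $L$ is simple and pure of weight $a$, then for every choice of $y\in C$,
\[
 \ch_\lambda L=\sum_p\dim(e_\lambda L^p)\,v^{2p-n(\lambda)-a}.
\]
\end{corollary}

\begin{proof}
Put $d=a+n(\lambda)$, and let $2p<d$. Suppose that $x\in e_\lambda L^p$
satisfies $y^{d-2p}x=0$. Then $e^{-zy}x\in e_\lambda F_{d-p-1}$, which is
orthogonal to $F_p$. Lemma~\ref{lem:far} with $\phi=1$ gives $x=0$. So
$y^{d-2p}:e_\lambda L^p\to e_\lambda L^{d-p}$ is injective. The two spaces are
dual, so it is bijective. This determines the Jordan type of $y$.
\end{proof}

\subsection{The limit lattice}
Let $\cX$ be a graded $A[t]$-module, free of finite rank over $\C[t]$, where
$\deg t=1$. Suppose that it has an invariant form with values in
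$\C[t^{\pm1}]$, where $\bar t=t$, and that
\begin{equation}\label{eq:weight}
 \langle e_\lambda\cX^p,e_\lambda\cX^q\rangle
 \subset\C\,t^{p+q-n(\lambda)-a}.
\end{equation}
Let $J^j\cX_0$ be the image of $\{x:\langle x,\cX\rangle\subset t^j\C[t]\}$ in
the fibre $\cX_0$. It is a graded submodule, and $t^{-j}\langle\,,\rangle$
induces a form of weight $a+j$ on $\gr_J^j\cX_0$. For $t>0$, filter the fibre
$\cX_t$ by the images $F_p$ of the $\cX^p$. By homogeneity, the eigenvalues of
$\fa$ on $\cX_t$ are proportional to $t$.

\begin{theorem}\label{thm:deg}
Suppose that $\cX_t$ is polarized for small $t>0$. Then $\gr^j_J\cX_0$ is pure
of weight $a+j$. Moreover, there is a continuous family of Hermitian filtered
modules $N_r$ such that $N_r\simeq\cX_{r^2}$ for small $r>0$, and $N_0$ is the
orthogonal sum of the $\gr_J^j\cX_0$.
\end{theorem}

\begin{proof}
\emph{Step 1: the generators are bounded.}
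Compute $\tau_p$ in a basis of $\cX^p$. After multiplication by a power of $t$,
it is analytic in $(y,t)$ near $t=0$ and does not vanish identically at $t=0$.
By the limit principle, it is nonzero at $(0,0)$. So the derivatives of
$\log|\tau_p|$ in $y$, at $y=0$, stay bounded as $t\to0$.

Let $h$ be the Hodge metric at $y=0$. By \eqref{eq:norm}, \eqref{eq:wall1} and
\eqref{eq:wall2}, the elements of $\fa$ and the operators $\su,\sv$ have bounded
norm. The $\varsigma$ are unitary. The operator $(1+\alpha)^{-1}$ is bounded,
because $\alpha$ is bounded and $\det(1+\alpha)\to1$. Hence all generators of
$A$ are bounded.

\step{Step 2: the lattice.}
Let $\cO$ be the ring of convergent power series in a real variable $r$, and let
$\mathcal K$ be its fraction field. Put $t=r^2$ and
$\mathcal V=\cX\otimes_{\C[t]}\mathcal K$, filtered by $F_p=\mathcal K\cX^p$.
The Hodge decomposition at $y=0$ is defined over $\C(t)$, and positive elements
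of $\R(t)$ have square roots in $\mathcal K$. So $\mathcal V$ has an
$h$-orthonormal basis adapted to that decomposition. Its $\cO$-span is
\[
 \Lambda=\{x\in\mathcal V:h(x,x)\in\cO\}.
\]
By Step~1, $\Lambda$ is $A$-stable. The form $B_0$ is unimodular on each
$F_p\cap\Lambda$. Since $\det g$ is a unit, $\langle\,,\rangle$ is unimodular on
$\Lambda$.

Let $N_r$ be the fibre of $\Lambda$ at $r$. The module $N_0$ is nilpotent and
has $\tau_p(0)\ne0$ for all $p$. It is polarized by Corollary~\ref{cor:limit}.

\step{Step 3: the lattice is graded.}
For $z>0$, define an automorphism $\chi_z$ of $\mathcal V$ by
$\chi_z(x\otimes f(r))=z^{2p}x\otimes f(zr)$ for $x\in\cX^p$. It preserves $F$
and normalizes $A$. The lattice $\Lambda'=\chi_z\Lambda$ is thus $A$-stable. By
\eqref{eq:weight}, $\langle\,,\rangle$ is integral on it, and so is $B_0$.

The line $\det F_p$ has a homogeneous generator, so $\chi_z$ fixes every lattice
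in that line. Hence $F_p\cap\Lambda'$ and $F_p\cap\Lambda$ have the same volume,
and $B_0$ is unimodular on $F_p\cap\Lambda'$. It follows that $\Lambda'$ is the
sum of its intersections with the Hodge summands. On these $h=\pm B_0$ is
integral, so $\Lambda'\subset\Lambda$. This holds for all $z$. Therefore
$\Lambda$ and each $F_p\cap\Lambda$ are spanned by homogeneous elements, where
$\deg r=\frac12$.

\step{Step 4: the elementary divisors.}
Apply Proposition~\ref{prop:split} to $N_0$. It gives an orthogonal filtered
decomposition $N_0=\bigoplus N(j)$, where $N(j)$ is the sum of the simple
summands with integer $j$. Choose homogeneous bases of the $N(j)$. Lift them to
elements $x_i'\in F_{p_i}\cap\Lambda$ of degree $p_i-j_i/2$, with $x'_i$
reducing into $N(j_i)$.

Put $x_i=r^{j_i}x'_i$. This element of $F_{p_i}$ is homogeneous of degree $p_i$,
so it lies in $\cX^{p_i}$. The elements $t^{p-p_i}x_i$ with $p_i\le p$ are
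linearly independent in $\cX^p$, and there are $\dim\cX^p$ of them. Hence the
$x_i$ form a basis of $\cX$.

Modulo $r$, the Gram matrix of the $x'_i$ is block diagonal, with invertible
blocks indexed by $j$. Make the blocks orthogonal by adding to $x'_i$ an
$r\cO$-combination of the $x'_l$ with $j_l<j_i$. This changes $x_i$ only by an
element of $r(\cX\otimes\cO)$. Now $\cX\otimes\cO$ is an orthogonal sum of
blocks, and $t^{-j}\langle\,,\rangle$ is unimodular on the $j$-th one. So
$J^j\cX_0$ is spanned by the $x_i$ with $j_i\ge j$.

The matrices of an element of $A$ in the bases $(x_i)$ and $(x'_i)$ have the
same diagonal blocks. Hence $x_i\mapsto x'_i$ induces an isomorphism of modules
$\gr_J^j\cX_0\simeq N(j)$. It respects the forms and carries the degree
filtration to $F$. Both assertions follow.
\end{proof}

\subsection{Proof of the main theorem}
Let $I$ be the $W$-orbit containing the weights of $\delta$, and regard $\delta$
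as a simple nilpotent $A_M$-module. For $\zeta\perp M$, write $U_\zeta$ for the
twist of an $A_M$-module $U$ by the automorphism $\xi\mapsto\xi+(\xi,\zeta)$,
which fixes the $e_\lambda$ and the $\psi_s$.

\step{Step 1: simple modules are pure.}
There is a vector $0\ne u\in e_\mu\delta$ killed by $\fa$, for some $\mu\in I$.
Fix $\eta'\in C$. Form the lattice $A_M\otimes_{S_I}\C[t]$, where $e_\mu$ acts
on $\C[t]$ by $1$ and $\xi$ acts by $t(\xi,\eta')$. Its fibre at $0$ surjects
onto $\delta$. The form \eqref{eq:form} is homogeneous, since $\pr$ is a
polynomial in $\eta'/t$.

Theorems~\ref{thm:ps} and~\ref{thm:deg}, applied to $R_M$, give a family $N_r$.
The module $\delta$ is an orthogonal filtered summand of $N_0$, and it is pure,
say of weight $a(\delta)$. Taking $M=\Delta$, we see that every simple nilpotent
$A$-module has a pure structure.

\step{Step 2: the induced module is polarized.}
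Fix a small $t>0$, and put $\zeta=t\eta$. The modules
$Y_r=A\otimes_{A_M}(N_r)_\zeta$, with their induced forms and filtrations, form
a continuous family for small $r\ge0$. For $r>0$, transitivity of induction
gives $Y_r\simeq P(\mu,\zeta+r^2\eta')$, which is polarized. We check that no
$\tau_p$ vanishes identically for $Y_0$.

Take $y=z\xi$ with $\xi\in C$, and let $z\to\infty$. Use the basis
$\psi_w\otimes u_i$, where $w\in W^M$ and $(u_i)$ is a basis of $N_0$ adapted to
$F$ and the $e_\lambda$. Multiply $\psi_w\otimes u_i$ by
$e^{z(\xi,w\zeta)/2}$. For $w'<w$ we have $(\xi,w'\zeta)>(\xi,w\zeta)$. By
Lemma~\ref{lem:bw}, the Gram matrix on $F_p$ is therefore block diagonal up to
exponentially small terms. Its blocks are the Gram matrices of
\[
 \langle e^{-zw^{-1}\xi}\phi_w\,\cdot,\cdot\rangle
 \quad\text{on }e_\lambda F_{p-q(w,\lambda)}N_0 .
\]
Here $\fa$ acts nilpotently on $N_0$, and $\phi_w$ is the Taylor expansion at
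$\zeta$ of $w^{-1}(g)^{-1}\prod_{\beta\in R(w)}c_\beta c_{-\beta}$. It is a
unit, because $R(w)\cap R_M=\emptyset$.

The vector $w^{-1}\xi$ lies in the open chamber of $R_M$. By
Lemma~\ref{lem:far}, each block has entries polynomial in $z$ and a determinant
that is a nonzero polynomial. So $\tau_p(z\xi)\ne0$ for large $z$. By
Corollary~\ref{cor:limit}, $Y_0$ is polarized, and so is its summand
$A\otimes_{A_M}\delta_{t\eta}$.

\step{Step 3: semisimplicity and multiplicities.}
Put $\cX=A\otimes_{A_M}\delta[t]$, with $\xi$ acting on $\delta[t]$ as
$\xi+t(\xi,\eta)$. By Lemma~\ref{lem:pbw}, its $t$-adic completion is
$X_{\C[[t]]}$, and the two projections $\pr$ agree by uniqueness. By
\eqref{eq:form}, the filtration \eqref{eq:J} is $J^\bullet\cX_0$. The form
satisfies \eqref{eq:weight} with
\[
 a=a(\delta)-\sum_{\beta\in R^+\setminus R_M}m_\mu(\beta).
\]
This sum does not change when $\mu$ moves in its $W_M$-orbit. By Step~2 and
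Theorem~\ref{thm:deg}, $\gr^j_JX$ is pure of weight $a+j$. In particular it is
semisimple.

The weight of a simple pure module is determined by its grading. So $J^jX$ is
the largest graded submodule of $A\otimes_{A_M}\delta$ whose graded composition
factors all have weight at least $a+j$. This description does not involve
$\eta$, which proves (1).

By Corollary~\ref{cor:HL}, the left side of \eqref{eq:ch} is
$\sum_{\lambda,p}\dim(e_\lambda\cX_0^p)\,v^{2p-n(\lambda)-a}\mathbf e^\lambda$.
Evaluate this using $\cX_0=\bigoplus_{w\in W^M}\psi_w\otimes\delta$, the first
identity in \eqref{eq:n}, and Corollary~\ref{cor:HL} for $\delta$. The result is
the right side of \eqref{eq:ch}.

\step{Step 4: signs.}
Let $k$ and $I$ be real. Then $\omega=\prod_{\beta>0}\tilde c_\beta/c_\beta$ is
a unit of $\widehat S_I$ with real coefficients. One checks on $\widehat S_I$
and on the $\tilde c_\alpha s$ that $h^\bullet=\omega h^\dagger\omega^{-1}$. So
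$\langle\,,\rangle\mapsto\langle\omega^{-1}\cdot,\cdot\rangle$ converts
$\dagger$-invariant forms into $\bullet$-invariant forms. It respects orthogonal
sums of submodules and the passage to layers. On $X_{\C[[t]]}$ it produces the
extension of a $\bullet$-invariant form on $\delta_t$. By Schur's lemma, that
form is the given one times a unit of $\R[[t]]$.

For each irreducible $L$, fix one pure structure. Let $a(L)$ be its weight and
$(\,,\,)_L$ its $\bullet$-form. Any other pure structure on $L$ raises the
degrees by some integer $i$. It has weight $a(L)+2i$, and its form is a positive
multiple of $(-1)^i$ times the fixed one. Since $\gr_J^jX$ is pure of weight
$a+j$, part (3) holds with $b=a$ or $b=a+2$, according to the sign of the unit.
\qed

\section{Consequences and generalizations}\label{sec:cons}

\subsection{Standard modules}
Let $k$ be real. The module $X$ is \emph{standard} if there is $\nu\in C_M$ such
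that every weight $\lambda$ of $\delta$ satisfies
$\operatorname{Re}\lambda\in\nu-\sum_{\alpha\in M}\R_{\ge0}\alpha$. By the
Langlands classification \cite{Ev,KR}, the standard modules $X_\gamma$ have
unique irreducible quotients $L_\gamma$. These exhaust the irreducible modules
without repetition, and the decomposition matrix is unitriangular. Write
$\ch X_\gamma$ for the right side of \eqref{eq:ch}. It involves only the graded
character of the essentially tempered module $\delta$.

\begin{corollary}\label{cor:standard}
One has $J^0X_\gamma=X_\gamma$ and $\gr_J^0X_\gamma=L_\gamma$. If no $k_\alpha$
is zero, then \eqref{eq:ch} determines all layer multiplicities. In that case
$\ch L_\gamma$ is the unique element of
$\ch X_\gamma+\sum_{\gamma'}v\Z[v]\ch X_{\gamma'}$ invariant under
$v\mapsto v^{-1}$.
\end{corollary}

\begin{proof}
The element $\nu$ is central in $\Hh_M$. On $1\otimes\delta$ its eigenvalue has
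real part $|\nu|^2$. On the quotient the real parts are
$(\nu,w\operatorname{Re}\lambda)\le(\nu,w\nu)<|\nu|^2$, with $1\ne w\in W^M$. So
$\pr$ is defined over $\C[[t]]$, and $J^0X=X$. A submodule on which $\pr$ is
nonzero contains $1\otimes\delta$. Hence $J^1X$ is the maximal submodule.

For real nonzero parameters, the weight characters of the irreducible modules
are linearly independent \cite[Theorem~4.4.2]{BC}; see also \cite{Mac}. The
$\ch L$ are therefore independent over $\Z[v^{\pm1}]$. They are invariant under
$v\mapsto v^{-1}$ by definition. By \eqref{eq:ch}, the matrix expressing the
$\ch X_\gamma$ through them is unitriangular, with off-diagonal entries in
$v\Z[v]$. The remaining assertions follow.
\end{proof}

\subsection{Geometric parameters}
To recover intersection cohomology, we show that the grading of $A$ is
essentially unique.

\begin{proposition}\label{prop:unique}
Let $\cB$ be a graded algebra, bounded below and with finite-dimensional
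homogeneous pieces. Suppose that $\widehat\Hh\simeq\prod_d\cB^d$, with
$e_\lambda\in\cB^0$ and $\fa e_\lambda\subset\cB^2$. Suppose also that
$\dim e_\lambda\cB^de_\mu=\dim e_\mu\cB^de_\lambda$ for all $\lambda,\mu,d$.
Then an inner automorphism of $\widehat\Hh$ carries $e_\lambda\cB^de_\mu$ onto
$e_\lambda A^pe_\mu$, where $d=2p-n(\lambda)+n(\mu)$.
\end{proposition}

\begin{proof}
Let $D_A$ and $D_\cB$ be the derivations of $\widehat\Hh$ that multiply the
respective homogeneous pieces by $d$. Their difference $D$ kills $S_I$.
Derivations are continuous for the adic topology of the centre, so $D$ kills
$\widehat S_I$. It therefore extends to $\widehat Q_I\rtimes W$.

The subalgebra $\widehat Q_I$ is its own centralizer. So $D(w)=\phi_ww$, where
$(\phi_w)$ is an additive cocycle with values in $\widehat Q_I$. Since
$D(\psi_s)=\phi_s\psi_s+\phi_s\alpha^{-1}\varepsilon_\alpha$ lies in
$\widehat\Hh$, Lemma~\ref{lem:pbw} gives $\phi_s\in\widehat S_I$. Averaging over
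$W$ shows that $D=\operatorname{ad}\phi$ for some $\phi\in\widehat S_I$.

Write $\phi=\sum\kappa_\lambda e_\lambda+D_A(\phi')$, with
$\kappa_\lambda\in\C$ and $\phi'\in\widehat S_I$. Conjugation by $\exp\phi'$
reduces us to the case $\phi'=0$. The two gradings on
$e_\lambda\widehat\Hh e_\mu\ne0$ then differ by the shift
$\kappa_\lambda-\kappa_\mu$. Both have graded dimensions symmetric in $\lambda$
and $\mu$; for $A$ this follows from \eqref{eq:n}. So the shift is zero.
\end{proof}

Now let $\Hh$ be the algebra attached by Lusztig to any cuspidal local system
for a connected reductive group $G$, with the scaling parameter specialized to a
positive number. We use his realization of its modules \cite{Lu95,Lu02} in the
following form. See \cite[Theorem~2.5, Propositions~3.5 and~B.4]{Sol2}, and
\cite[Lemma~3.3]{Ciu} for the grading at a fixed scaling parameter.

For a central character $\sigma$ there is a $G_\sigma$-equivariant complex
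$K=\bigoplus_{\lambda\in I}K_\lambda$ on the corresponding graded piece of
$\operatorname{Lie}G$. Each $K_\lambda$ is the proper direct image of a
perversely normalized cuspidal coefficient, of finite monodromy, on one
component of the fixed incidence variety. Up to the Iwahori--Matsumoto
involution, the following hold.
\begin{itemize}
\item $\widehat\Hh\simeq\prod_d\operatorname{Ext}^d_{G_\sigma}(K,K)$. The
$e_\lambda$ are the projectors onto the $K_\lambda$, and $\fa e_\lambda$
consists of first Chern classes.
\item $K=\bigoplus_\gamma L_\gamma\otimes\IC_\gamma$, with graded multiplicity
spaces. Here $\gamma$ runs over enhanced orbits $(\cO_\gamma,\rho_\gamma)$.
\item $X_\gamma=\Hom(\rho_\gamma,H^\bullet i_\gamma^!K)$, where $i_\gamma$ is
the inclusion of a point of $\cO_\gamma$ and $\Hom$ is taken over the component
group of its stabilizer.
\end{itemize}
Put $d_\gamma=\dim\cO_\gamma$.

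\begin{corollary}\label{cor:IC}
For every such algebra,
\[
 [\gr^j_JX_\gamma:L_{\gamma'}]
 =\dim\Hom\bigl(\rho_\gamma,H^{j+d_\gamma}i_\gamma^!\IC_{\gamma'}\bigr).
\]
At a real central character there are signs $\epsilon_\gamma$ with the following
property. If the form on $X_\gamma$ induces $(\,,\,)_{L_\gamma}$ on its head,
then every copy of $L_{\gamma'}$ in layer $d_{\gamma'}-d_\gamma-2i$ has sign
$\epsilon_\gamma\epsilon_{\gamma'}(-1)^i$.
\end{corollary}

\begin{proof}
Verdier duality followed by complex conjugation fixes each $K_\lambda$ and each
$\IC_\gamma$. So the Ext algebra has symmetric dimensions, and each
$e_\lambda L_\gamma$ is graded symmetrically about $0$. By
Proposition~\ref{prop:unique}, the geometric grading is ours, with
$e_\lambda N^p$ placed in degree $2p-n(\lambda)$.

The module $X_\gamma$ is indecomposable, so its grading is unique up to shift.
By Step~3 of the proof of the main theorem, layer $j$ consists of the graded
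composition factors centred $j$ degrees above the head. In the geometric model,
$H^di_\gamma^!\IC_{\gamma'}$ contributes the factors centred in degree $d$, and
the head occurs for $d=d_\gamma$. This gives the formula. The signs follow from
part (3), with
$\epsilon_\gamma=(-1)^{\lfloor(d_\gamma-a(L_\gamma))/2\rfloor}$.
\end{proof}

For equal parameters and real central character, the first formula is that of
\cite{Ciu}. In general the corollary gives the multiplicity formula and the sign
rule conjectured in \cite[Section~6]{BC}.

\subsection{Twisted algebras and $p$-adic groups}
Let a finite group $\Gamma$ act on $\fa$ by isometries preserving $\Delta$ and
$k$, and let $\natural$ be a $2$-cocycle of $\Gamma$. For $\eta\in C_M$ with
stabilizer $\Gamma_\eta$, put
\[
 \Hh'=\Hh\rtimes\C[\Gamma,\natural],\qquad
 \Hh'_\eta=\Hh_M\rtimes\C[\Gamma_\eta,\natural].
\]
For an irreducible $\Hh'_\eta$-module $\delta$, the projection $\pr$ and the
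filtration \eqref{eq:J} on $\Hh'\otimes_{\Hh'_\eta}\delta$ are defined as
before.

\begin{corollary}\label{cor:twisted}
The Jantzen layers of $\Hh'\otimes_{\Hh'_\eta}\delta$ are semisimple.
\end{corollary}

\begin{proof}
By Clifford's theorem, $\delta$ is semisimple over $\Hh_M$. The deformed module
is the direct sum of the translates of $\Hh\otimes_{\Hh_M}\delta_t$ by
$\Gamma/\Gamma_\eta$. The projection $\pr$ kills every translate except the
first, because distinct dominant vectors are not $W$-conjugate. So the
filtration is the direct sum of translates of filtrations covered by the main
theorem. Its layers are semisimple over $\Hh$. By Maschke's argument they are
semisimple over $\Hh'$.
\end{proof}

\begin{corollary}\label{cor:padic}
Let $\mathsf G$ be a connected reductive group over a non-archimedean local
field, and $\mathsf P$ a parabolic subgroup with Levi factor $\mathsf L$. Let
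$\varpi$ be an irreducible smooth complex representation of $\mathsf L$, and let
$\eta\in\fa_{\mathsf L}^*$ be real and strictly positive for $\mathsf P$. Then
the Jantzen filtration defined by the standard intertwining operator
\[
 I_{\mathsf P}^{\mathsf G}(\varpi\otimes\chi_{t\eta})\longrightarrow
 I_{\overline{\mathsf P}}^{\mathsf G}(\varpi\otimes\chi_{t\eta})
\]
has semisimple layers. In particular, the leading term of this operator at $t=0$
has semisimple image.
\end{corollary}

\begin{proof}
Write the cuspidal support of $\varpi$ as $\sigma\otimes\chi_\lambda$. Here
$\sigma$ is a unitary supercuspidal representation of a Levi subgroup
$\mathsf M\subset\mathsf L$, and $\lambda\in\fa=\fa_{\mathsf M}^*$ is real. Take
positive roots from a parabolic subgroup in $\mathsf P$ with Levi factor
$\mathsf M$.

We use Solleveld's equivalence \cite[Theorem~B and Sections~7--8]{Sol1}. It
identifies the finite length representations of $\mathsf G$ whose cuspidal
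supports are real twists of $\sigma$ with the finite-dimensional modules with
real weights over a twisted algebra $\Hh'$. For $\mathsf L$, the corresponding
algebra is $\Hh'_\eta$. These equivalences turn $I_{\mathsf P}^{\mathsf G}$ into
induction. They match the actions of the centres through
$\lambda\mapsto\sigma\otimes\chi_\lambda$. By Bernstein's second adjointness and
Frobenius reciprocity, $I_{\overline{\mathsf P}}^{\mathsf G}$ is the right
adjoint of the right adjoint of $I_{\mathsf P}^{\mathsf G}$. It therefore
becomes coinduction.

Apply the equivalences modulo every power of $t$. The representation
$\varpi\otimes\chi_{t\eta}$ gives a free $\C[[t]]$-deformation $\tilde\delta$ of
an irreducible module $\delta$, with central character $\lambda+t\eta$. After
twisting by $-t\eta$, the algebra $\Hh'_\eta$ acts through a fixed
finite-dimensional quotient $E$. By Burnside's theorem and Nakayama's lemma,
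$E[[t]]$ surjects onto $\End_{\C[[t]]}\tilde\delta$. That ring has no nonzero
nilpotent ideal, so the radical of $E$ acts by zero. The twisted deformation is
thus constant, and $\tilde\delta\simeq\delta_t$.

Over $\C((t))$, the intertwiners from the induced to the coinduced module are
the multiples of the one defined by $\pr$. So the two filtrations agree up to a
shift, and Corollary~\ref{cor:twisted} applies.
\end{proof}

\appendix
\section{The \texorpdfstring{$A_1$}{A1} model}\label{app}

Let $R=\{\pm\alpha\}$ and $k\ne0$, and take $\zeta=t\alpha$ with $0<t<1$. We use
the basis $1\otimes1$, $\psi_s\otimes1$ of $P(\mu,\zeta)$.

If $\alpha(\mu)=k$, both vectors have degree $0$, and the Gram matrix is
$\operatorname{diag}(1,t)$. The layers are numbered $0$ and $1$, and
\eqref{eq:ch} gives $\mathbf e^\mu+v\,\mathbf e^{-\mu}$.

If $\mu=0$, the second vector has degree $-1$, and the Gram matrix is
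\[
 \begin{pmatrix}1&-t^{-1}\\-t^{-1}&0\end{pmatrix}.
\]
There is a single layer, numbered $-1$, and \eqref{eq:ch} gives
$(1+v^{-2})\mathbf e^0=v^{-1}(v+v^{-1})\mathbf e^0$. Moreover
\[
 \tau_{-1}(z\alpha)
 =t^{-2}\Bigl(\frac{e^{-zt}}{1+t}-\frac{e^{zt}}{1-t}\Bigr)<0\qquad(z\ge0).
\]
Without the factor $g$, this determinant would vanish on the wall $z=0$. The
factor moves that zero outside the closed chamber, which is what allows
reflection in the wall.

\begin{thebibliography}{99}
\bibitem{ALTV} J. Adams, M. van Leeuwen, P. Trapa and D. Vogan, \emph{Unitary
representations of real reductive groups}, Ast\'erisque 417 (2020).
\bibitem{BC} D. Barbasch and D. Ciubotaru, \emph{Hermitian forms for affine
Hecke algebras}, arXiv:1312.3316.
\bibitem{BB} A. Beilinson and J. Bernstein, \emph{A proof of Jantzen
conjectures}, Adv. Soviet Math. 16, Part 1 (1993), 1--50.
\bibitem{BK} J. Brundan and A. Kleshchev, \emph{Blocks of cyclotomic Hecke
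algebras and Khovanov--Lauda algebras}, Invent. Math. 178 (2009), 451--484.
\bibitem{Ciu} D. Ciubotaru, \emph{Jantzen filtrations for graded affine Hecke
algebras}, arXiv:2609.03651.
\bibitem{Dro} J. Droschl, \emph{Generalized Jantzen filtration, hyperbolic
restriction, and characteristic cycles}, arXiv:2608.29312.
\bibitem{Ev} S. Evens, \emph{The Langlands classification for graded Hecke
algebras}, Proc. Amer. Math. Soc. 124 (1996), 1285--1290.
\bibitem{FH} R. Fujita and D. Hernandez, \emph{Monoidal Jantzen filtrations},
arXiv:2402.13544.
\bibitem{Gin} V. Ginzburg, \emph{Geometrical aspects of representation theory},
Proc. ICM (Berkeley, 1986), 840--848.
\bibitem{Gri} P. Griffiths, \emph{Periods of integrals on algebraic manifolds,
III}, Publ. Math. IH\'ES 38 (1970), 125--180.
\bibitem{KR} C. Kriloff and A. Ram, \emph{Representations of graded Hecke
algebras}, Represent. Theory 6 (2002), 31--69.
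\bibitem{Lu89} G. Lusztig, \emph{Affine Hecke algebras and their graded
version}, J. Amer. Math. Soc. 2 (1989), 599--635.
\bibitem{Lu95} G. Lusztig, \emph{Cuspidal local systems and graded Hecke
algebras, II}, CMS Conf. Proc. 16 (1995), 217--275.
\bibitem{Lu02} G. Lusztig, \emph{Cuspidal local systems and graded Hecke
algebras, III}, Represent. Theory 6 (2002), 202--242.
\bibitem{Mac} M. J. Mackie, \emph{Weights and characters for affine Hecke
algebras}, arXiv:2607.10010.
\bibitem{Rog} J. Rogawski, \emph{On modules over the Hecke algebra of a $p$-adic
group}, Invent. Math. 79 (1985), 443--465.
\bibitem{Rou} R. Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.
\bibitem{Sau} J. Sauter, \emph{Generalized quiver Hecke algebras},
arXiv:1306.3892.
\bibitem{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities
of the period mapping}, Invent. Math. 22 (1973), 211--319.
\bibitem{Sol1} M. Solleveld, \emph{Endomorphism algebras and Hecke algebras for
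reductive $p$-adic groups}, arXiv:2005.07899.
\bibitem{Sol2} M. Solleveld, \emph{Graded Hecke algebras, constructible sheaves
and the $p$-adic Kazhdan--Lusztig conjecture}, arXiv:2106.03196v3.
\bibitem{Suz} T. Suzuki, \emph{Rogawski's conjecture on the Jantzen filtration
for the degenerate affine Hecke algebra of type $A$}, Represent. Theory 2
(1998), 393--409.
\bibitem{Wil} G. Williamson, \emph{Local Hodge theory of Soergel bimodules},
Acta Math. 217 (2016), 341--404.
\end{thebibliography}
\end{document}
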